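# Local detection of the p-rationality of height-zero characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let χ be a height-zero character of a finite group G, with defect group D. We prove a congruence that reads off the p-rationality level of χ, when it is at least 2, from the values of χ on one coset of D in DC_G(D). This proves the conjecture of Hung and Schaeffer Fry on defect normalizers and the conjecture of Navarro and Tiep on Sylow restrictions, for all finite groups and all primes. The proof uses the classification of finite simple groups.

## 1. Introduction

Fix a prime p and write ℚ_n for the n-th cyclotomic field. The *level* lev(χ) of a virtual character χ is the p-adic valuation of the least n with ℚ(χ) ⊆ ℚ_n.

**Conjecture 1** (Hung–Schaeffer Fry [HSF]). If χ ∈ Irr(G) has height zero and defect group D, and lev(χ) ≥ 2, then lev(χ) = lev(χ_{N_G(D)}).

**Conjecture 2** (Navarro–Tiep [NT, Conjecture C]). If χ ∈ Irr(G) has p′-degree and level a ≥ 1, and P ∈ Syl_p(G), then ℚ_p(χ_P) = ℚ_{p^a}.

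### Previous results

The main theorems of [HSF] prove Conjecture 1 for cyclic defect groups and Conjecture 2 for characters of prime degree. That paper also treats several families of quasisimple groups. Conjecture 2 is further known for:

- quasisimple groups when p = 2 (Navarro–Tiep [NT]);
- p-solvable groups (Isaacs–Navarro [IN]), with a recent extension to arbitrary degrees by Zhou and Liu [ZL];
- finite reductive groups in characteristic p (Hung [Hu]).

Hung [Hu] also determines the level of Deligne–Lusztig characters of p′-degree. Related work includes the description of the fields of 2-height-zero characters [NRTV], a level-preserving McKay bijection [RSF], and the invariance of the level under certain perfect isometries [Li]. To my knowledge, both conjectures have remained open in general.

### New results

Let 𝔭 be a maximal ideal containing p in the ring of algebraic integers.

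**Theorem A.** *Let G be a finite group and let χ ∈ Irr(G) have height zero in a p-block with defect group D. Let y ∈ C_G(D) be p-regular, let e ≥ 1, and put D_e = [D,D]D^{p^e}. Then*

$$\frac1{|D_e|}\sum_{u\in D_e}\chi(yu)\equiv\begin{cases}\chi(y)&\text{if }\operatorname{lev}(\chi)\le e,\\ 0&\text{if }\operatorname{lev}(\chi)>e\end{cases}\pmod{\mathfrak p}.$$

One can always choose y with χ(y) ∉ 𝔭 (Lemma 2.3).

**Theorem B.** *In this situation, suppose that a = lev(χ) ≥ 2 and χ(y) ∉ 𝔭. Let m be the order of y. Then*

$$\mathbb Q_{pm}\big(\chi(yu):u\in D\big)=\mathbb Q_{p^am},$$

*and p^a divides the exponent of D/[D,D]. In particular Conjecture 1 holds, even with ⟨y⟩×D in place of N_G(D).*

**Theorem C.** *Conjecture 2 holds for all finite groups and all primes.*

**Corollary D.** *Let H ≤ G and let η ∈ Irr(H) have level at least 2. Let χ be obtained from η by ordinary induction, or by Lusztig induction in characteristic different from p. If p ∤ χ(1), then lev(χ) = lev(η).*

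Corollary D answers the question on ordinary induction in [Hu]. It also completes the proof of the conjecture on Lusztig induction in [Hu], whose defining-characteristic case is proved there.

### Method

We refine an invariant of Isaacs and Navarro [IN] to a ring homomorphism. We show that it is compatible with a class of p-permutation bimodules that includes Lusztig induction. This lets us treat Lusztig induction like ordinary induction in a minimal counterexample. The characters of Lie type to which this step does not apply are shown directly to have level at most 1.

The results quoted about quasisimple groups are listed in §4.1. They include a GAP computation from [HSF]. We also use the Atlas table of the Tits group.

## 2. An invariant modulo p

Let 𝒪 be a complete discrete valuation ring of characteristic 0 with algebraically closed residue field 𝔽. We assume that it contains enough roots of unity and that its valuation is compatible with 𝔭. Bars on scalars denote reduction to 𝔽. For standard block theory see [N98, Th]. The defect of χ ∈ Irr(G) is defined by p^{d(χ)}χ(1)_p = |G|_p.

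Let Γ_e be the group of automorphisms of ℚ^{ab} that fix all p′-roots of unity and all p^e-th roots of unity. It is a pro-p group, and lev(χ) ≤ e if and only if χ is Γ_e-fixed. **Fix e ≥ 1 and put Γ = Γ_e.**

Let Q be a p-group and Lin(Q) its group of linear characters. For an 𝒪-linear combination f of characters of Q, put

$$\pi(f)=\sum_{\lambda\in\operatorname{Lin}(Q)}\overline{[f,\lambda]}\;\lambda^{p^e}\ \in\ \mathbb F[\operatorname{Lin}(Q)].$$

Let ι(f) be the coefficient of the identity in π(f). Let δ(f) be the sum of all coefficients, which is the reduction of f(1). The letter t will stand for either δ or ι.

**Lemma 2.1.**

(a) *π vanishes on characters induced from proper subgroups.*

(b) *π(ff′) = π(f)π(f′).*

(c) *If f is a Γ-fixed virtual character, then π(f) = δ(f)·1.*

*Proof.* (a) This is the idea of [IN, Lemma 3.1]. If f is induced from R < Q, choose μ ∈ Lin(Q) of order p that is trivial on R. Both [f,λ] and λ^{p^e} are constant on cosets of ⟨μ⟩.

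(b) The characters induced from proper subgroups span an ideal that contains all nonlinear irreducible characters. By (a) it suffices to consider linear f and f′, where the claim is clear.

(c) Let b > e. The linear characters of order p^b are partitioned into the sets {λ^{1+jp^{b-1}} : 0 ≤ j < p}. Each set lies in a Γ-orbit, and its p members have the same p^e-th power. So each set contributes zero. ∎

Now let Q be a p-subgroup of G and χ a virtual character of G. For a in the algebra (𝒪G)^Q of Q-fixed points, define χ_a(u) = χ(au) for u ∈ Q. If a is an idempotent, then χ_a is a virtual character of Q. If y ∈ C_G(Q) is p-regular, then

$$\chi_y=\sum_{\omega\in\operatorname{Irr}\langle y\rangle}\omega(y)\,\chi_{e_\omega},\tag{1}$$

where the e_ω are the primitive idempotents of 𝒪⟨y⟩. These idempotents are Γ-fixed, so Lemma 2.1(c) gives

$$\pi(\chi_y)=\overline{\chi(y)}\cdot1\qquad\text{if }\chi\text{ is }\Gamma\text{-fixed}.\tag{2}$$

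For Q = D, the left side of the congruence in Theorem A reduces to ι(χ_y). Thus (2) proves the first case of Theorem A.

**Lemma 2.2.** *The following are equivalent:*

(i) *t(χ_y) ≠ 0 for some p-regular y ∈ C_G(Q);*

(ii) *t(χ_i) ≠ 0 for some idempotent i ∈ (𝒪G)^Q.*

*If they hold and χ is irreducible, then Q lies in a defect group of the block of χ.*

*Proof.* By (1), (i) implies (ii). Assume (ii). We may take i primitive. Put C = C_G(Q), and let Br_Q : (𝒪G)^Q → 𝔽C be the Brauer homomorphism.

Suppose Br_Q(i) = 0. By Rosenberg's lemma and Higman's criterion, the indecomposable 𝒪[Q×G]-module i𝒪G is projective relative to R×G for some R < Q. By Green's indecomposability theorem it is induced from R×G. Then χ_i is induced from R, contradicting Lemma 2.1(a).

So Br_Q(i) is a primitive idempotent. Lift it to an idempotent j ∈ 𝒪C. In (𝒪G)^Q, the idempotent j is the orthogonal sum of a conjugate of i and of primitive idempotents killed by Br_Q. Hence t(χ_j) = t(χ_i) ≠ 0.

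Pulling χ back along C×Q → G gives χ(cu) = Σ_{μ∈Irr(Q)} χ^μ(c)μ(u), with virtual characters χ^μ of C. By linearity, t(χ_c) ≠ 0 for some c ∈ C. Since χ^μ(c) ≡ χ^μ(c_{p′}) modulo 𝔭, (i) holds with y = c_{p′}.

Finally, suppose χ is irreducible with block idempotent b. Then i = ib, so Br_Q(b) ≠ 0, and Q lies in a defect group. ∎

When these conditions hold, we say that **t detects χ on Q**. For irreducible χ, we say that **t detects χ** if it does so on some subgroup of order p^{d(χ)}.

**Lemma 2.3.** *A character χ ∈ Irr(G) has height zero if and only if δ detects χ. In that case δ detects χ on each defect group.*

*Proof.* Put w(y) = |G:C_G(y)|χ(y)/χ(1), an algebraic integer.

Suppose χ has height zero and defect group D. A defect class of its block contains a p-regular y with D ∈ Syl_p(C_G(y)) and w(y) ∉ 𝔭. Then χ(y) ∉ 𝔭.

Conversely, suppose that χ(y) ∉ 𝔭 and that p^{d(χ)} divides |C_G(y)|. Integrality forces |C_G(y)|_p = p^{d(χ)} and w(y) ∉ 𝔭. By the min–max theorem [N98, Theorem 4.4], the block has defect at most d(χ). So χ has height zero. ∎

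Call χ ∈ Irr(G) **bad** if both δ and ι detect χ, but χ is not Γ-fixed. To finish the proof of Theorem A, we must show that there are no bad characters.

Call an (𝒪G,𝒪H)-bimodule **diagonal** if it is a direct summand of a finite direct sum of modules 𝒪[(G×H)/X] in which X∩(G×1) and X∩(1×H) are p′-groups. A ℤ-linear combination M of diagonal bimodules defines a map η ↦ M(η) on virtual characters, by tensoring over H. Ordinary induction is an example.

**Lemma 2.4.** *Let η ∈ Irr(H) and χ = M(η), with M as above. Then lev(χ) ≤ lev(η). If t detects χ on Q, then t detects η on a subgroup isomorphic to Q. In particular, if χ is bad and d(χ) = d(η), then η is bad.*

*Proof.* Summands of permutation 𝒪-lattices have p-rational characters. This gives the inequality.

Let M_0 be a diagonal bimodule and i ∈ (𝒪G)^Q an idempotent. Restrict to Q×H and replace the point stabilizers by their Sylow p-subgroups. We see that each indecomposable summand of iM_0 is a summand of 𝒪Q ⊗_{𝒪R} 𝒪H, where R ≤ Q acts on 𝒪H through an injective homomorphism φ : R → H. By Green's theorem, this summand has the form 𝒪Q ⊗_{𝒪R} j𝒪H for a primitive idempotent j ∈ (𝒪H)^{φ(R)}.

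Thus χ_i is a ℤ-linear combination of characters Ind_R^Q(η_j∘φ). The terms with R < Q are killed by t. So if t(χ_i) ≠ 0, some term has R = Q and t(η_j) ≠ 0. ∎

## 3. Normal subgroups

We use the following result of Murai and Knörr; see [NS, Proposition 2.5] and [N98, Theorem 9.26].

**(MK)** *Let χ ∈ Irr(G) have height zero and defect group D. Suppose that N ⊴ G and that χ_N is a multiple of θ ∈ Irr(N). Then θ has height zero and defect group D∩N.*

**Lemma 3.1.** *Let χ ∈ Irr(G) have height zero, and suppose t detects χ.*

(a) *t detects the inflation of χ to any finite central extension of G.*

(b) *Suppose N ⊴ G and χ = αβ, where α is a Γ-fixed character, α_N is irreducible, and β ∈ Irr(G/N). Then t detects β as a character of G/N.*

*In particular, both operations preserve height zero, and both preserve badness.*

*Proof.* Choose Q of order p^{d(χ)} and y with t(χ_y) ≠ 0.

(a) The preimage of ⟨y⟩×Q is nilpotent. Use its Sylow p-subgroup, which has the required order, and a p-regular preimage of y. Inflation does not change t.

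(b) By Lemma 2.2, Q is a defect group. By (MK), |QN/N| = p^{d(χ)−d(α_N)} = p^{d(β)}. By Lemma 2.1(b) and (2), π(χ_y) is a scalar multiple of π(β_y). Hence t(β_y) ≠ 0. ∎

**Lemma 3.2.** *Let χ ∈ Irr(G) be primitive of height zero. Let N ⊴ G, and suppose that the irreducible constituent θ of χ_N is Γ-fixed. Then there is a finite central extension G̃ of G such that N lifts isomorphically to a normal subgroup of G̃ and θ has a Γ-fixed extension to G̃.*

*Proof.* By [N18, Theorem 5.6], there is a finite central extension G_1 of G, containing N as a normal subgroup, to which θ has an extension α_1. The inflation of χ to G_1 is primitive of height zero. Let D be a defect group for it.

For σ ∈ Γ write α_1^σ = α_1μ_σ, with μ_σ a uniquely determined linear character of G_1/N. Then σ ↦ μ_σ is a continuous cocycle. Its p′-part is a homomorphism from a pro-p group to a p′-group, hence is trivial. So each μ_σ takes values in the group U of p-power roots of unity. We obtain a homomorphism

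$$c:G_1\to H^1(\Gamma,U),\qquad g\mapsto[\sigma\mapsto\mu_\sigma(g)],$$

whose image is a p-group.

Choose a p-regular y centralizing D with χ(y) ∉ 𝔭. By Gallagher's theorem α_1 is a factor of χ, so α_1(y) ∉ 𝔭. By (1), some character ψ = (α_1)_{e_ω} of D has p′-degree. As μ_σ(y) = 1, we have ψ^σ = ψ·(μ_σ)_D. Taking determinants gives

$$(\mu_\sigma)_D^{\,\psi(1)}=(\det\psi)^\sigma/\det\psi .$$

Therefore D ≤ ker c.

If c were nontrivial, D would lie in a normal subgroup of index p. Now χ vanishes on every element whose p-part is not conjugate into D. So χ would vanish outside this subgroup and be induced from it. This contradicts primitivity, so c is trivial.

Consequently, for a large enough finite subgroup U_0 ≤ U, the group

$$\tilde G=\{(g,\omega)\in G_1\times U_0:\ \mu_\sigma(g)\,\omega^\sigma=\omega\text{ for all }\sigma\in\Gamma\}$$

maps onto G_1. It is a central extension of G containing N×1. The character α(g,ω) = α_1(g)ω is a Γ-fixed extension of θ. ∎

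## 4. Quasisimple groups

### 4.1. Quoted results

Let **K** be a simple simply connected algebraic group in characteristic r ≠ p. Let F be a Steinberg endomorphism such that K = **K**^F is quasisimple. Let K ≤ K̃ come from a regular embedding. For a semisimple element s of the dual group K\*, let C(s) be its centralizer in **K**\*, and put A(s) = C(s)/C°(s).

Let ℰ_p(K,s_{p′}) be the union of the Lusztig series whose labels have p′-part s_{p′}. It is a union of p-blocks [CE, Theorem 9.12]. "Type" refers to the root system, so it includes twisted forms. As usual, GL^ε means GL for ε = 1 and GU for ε = −1.

Let θ ∈ ℰ(K,s) lie under θ̃ ∈ Irr(K̃). Let (s̃,ψ) be the Jordan label of θ̃, where s̃ lifts s and ψ is a unipotent character of the centralizer of s̃.

**(Q1)** [GM, §§2.5–2.6]. The number |K\*:C(s)^F|_{r′} divides θ(1), with equality for semisimple θ. The length of the K̃-orbit of θ divides |A(s)|. The group A(s) embeds in the fundamental group of the root system, and its exponent divides the order o(s).

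**(Q2)** [SV; DM90, §§6–7]. For F a Frobenius map, the labels can be chosen with two properties. If σ acts on |K̃|-th roots of unity as the m-th power, then θ̃^σ has label (s̃^m,ψ^σ). For central z, the label (zs̃,ψ) belongs to ẑθ̃, where ẑ is the linear character dual to z.

If all factors of C°(s) have type A or D_4, then θ̃ is determined by its multiplicities in the Deligne–Lusztig characters. If all have type A, then θ̃ is a rational linear combination of the Deligne–Lusztig characters of its series. This last statement also holds for the Ree groups.

**(Q3)** [Ge; GM, §4.5]. Unipotent characters are rational in types A, B, C, D. They have values in ℚ_3 in types G_2 and E_6. In types F_4, E_7, E_8 their fields are among ℚ, ℚ_3, ℚ_4, ℚ_5 and ℚ(√(±q)). The Suzuki and Ree groups are excluded from these statements; their unipotent characters have values in ℚ_24.

**(Q4)** Let K̃ = GL_n^ε(q). If p | q−ε, then ℰ_p(K̃,s̃_{p′}) is a single block [FS, Br]. For any q, each irreducible character of K̃ contains some irreducible character of some r-subgroup with multiplicity one. This is Kawanaka's theorem on generalized Gelfand–Graev characters; see [CS, §4].

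**(Q5)** Let p = 2. By [En] and [CE, Theorem 21.14], non-principal blocks in ℰ_2(K,1) occur only in exceptional types. They have central defect, apart from the following.

- In E_7 there are blocks with dihedral or generalized quaternion defect groups. The height-zero characters of such blocks are 2-rational (Brauer, Olsson; see [Sa, §8.1]).
- In E_8 there are two blocks. Each contains the constituents of the Lusztig induction of one of the two unipotent characters E_6[ζ_3^{±1}] (or ²E_6[ζ_3^{±1}]) of a Levi subgroup. These two characters are Galois conjugate, with field ℚ_3.

Moreover, if **K** has type E_7 and C(s_{2′}) has type A_5+A_2, then ℰ_2(K,s_{2′}) is a single block [KM, §5, Table 4].

**(Q6)** [Ma, §§2–3] with the main theorem of [ILNT]; see also [Hu, Lemma 4.2]. Consider a quasisimple group that is the group of fixed points of a simple simply connected group, in any characteristic. Its irreducible characters of odd degree are 2-rational, except possibly in types A and E_6 in odd characteristic.

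**(Q7)** [HSF, proof of Theorem 5.2]. Let S be quasisimple with p ∤ |Z(S)|. Suppose that S/Z(S) is alternating, sporadic, the Tits group, of Lie type with exceptional multiplier, or of Lie type in characteristic p > 2. Then all height-zero characters of S have level at most 1, unless p = 2 and S is the Tits group.

### 4.2. Rigid characters

Put **K**_0 = **K**, with one exception. If K = SL_n^ε(q) and p ∤ q−ε, put **K**_0 = **K**/Z(**K**)_p. In that case p is odd and F has no nontrivial fixed point on Z(**K**)_p. So in all cases **K**_0^F = K.

The character θ lies in the series of an element s_0 of the dual of **K**_0 that maps to s. Let Λ be the cocharacter lattice of a maximal torus containing s_0. Let Ŵ be the Weyl group extended by all diagram automorphisms. Call θ **rigid** if the stabilizer of s_0 in Ŵ fixes no nonzero vector of Λ⊗ℝ.

The next lemma adapts the method used by Bonnafé [Bo] for quasi-isolated elements. The *mark* of a node is its coefficient in the highest root, and the affine node has mark 1.

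**Lemma 4.1.** *Let θ be rigid. There is a set J of k nodes of the extended Dynkin diagram of* **K**\*, *forming one orbit of a group of diagram symmetries, whose complement is a basis of the root system of C°(s). If h is the common mark of these nodes, then o(s) divides kh. Moreover:*

(a) *Outside type A, the set J is A(s)-stable and kh ≤ 6. In types B, C, D and F_4 we have kh ≤ 4.*

(b) *In type A, the eigenvalues of s̃ are aζ^j for 0 ≤ j < k, where a is a scalar and ζ has order k. Their multiplicities are invariant under multiplication by ζ². If p ∤ q−ε, then p ∤ k.*

*Proof.* After conjugation, represent s_0 by a point x ∈ Λ⊗ℚ of the closed fundamental alcove. The stabilizer of x in Λ⋊Ŵ maps isomorphically onto the stabilizer of s_0 in Ŵ. By rigidity, x is its only fixed point.

Let Ω be the stabilizer of the alcove in Λ⋊Ŵ. The stabilizer of x is generated by Ω_x and the reflections in the walls through x. Let J be the set of vertices of the smallest face containing x. The barycentre of any Ω_x-orbit in J is fixed by all these generators. Hence J is one orbit and x is its barycentre.

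Each vertex is 0 or a fundamental coweight divided by its mark. So khx is a coweight, and o(s) divides kh. The roots that are integral on x have the complement of J as a basis. Outside type A, the group A(s) is a subgroup of Ω_x, and the bounds in (a) are read from the extended diagrams.

In type A the diagram is a cycle and Ω acts dihedrally. The eigenvalues are as stated, and their multiplicities are the successive gaps of J. Since J is a union of at most two orbits of a rotation group, the gaps have period at most 2. If p ∤ q−ε, then k divides |Ω|, which divides 2n_{p′}. ∎

**Proposition 4.2.** *A rigid character θ of height zero is Γ_1-fixed.*

*Proof.* First let K be a Suzuki or Ree group. If p = 2, then K is of type ²G_2 and its Sylow 2-subgroups have exponent 2, so the claim is clear. Let p be odd. If s = 1, use (Q3). Otherwise Lemma 4.1 shows that o(s) ≤ 3 and that C(s) has type 2A_1 or 2A_2. Then θ has values in ℚ_3 by (Q2).

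From now on F is a Frobenius map. Let X be the K̃-orbit of θ. We use two observations.

**(I)** *If s_p^p = 1 and ψ is Γ_1-fixed, then Γ_1 stabilizes X. It then fixes θ as soon as it fixes one member of X, and in particular if p ∤ |A(s)|.*

Indeed, for σ ∈ Γ_1 and m as in (Q2), we have s^m = s. So s̃^m = zs̃ with ẑ trivial on K, and σ fixes the restriction of θ̃ to K. The remaining assertions hold because Γ_1 is a pro-p group commuting with K̃, and |X| divides |A(s)|.

**(II)** *If all blocks in ℰ_p(K,s_{p′}) have the same defect, then p ∤ |C(s_{p′})^F : C(s)^F|.*

Indeed, by (Q1) a semisimple character in ℰ(K,s_{p′}) has defect ν_p|C(s_{p′})^F|. This is at most the common block defect d(θ). By (Q1) again, d(θ) ≤ ν_p|C(s)^F|.

**Case 1: type A.** We claim that p² ∤ k. Suppose otherwise. Then p | q−ε by Lemma 4.1(b). By (Q4) the blocks in ℰ_p(K,s_{p′}) are K̃-conjugate, so (II) applies.

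Put v = s̃_p, and let C be the centralizer of s̃_{p′} in GL_n^ε(q). Since A(s_{p′}) is a p′-group, (II) gives R ∈ Syl_p(C) such that v ∈ R and [v,R] consists of scalars.

Let V be an eigenspace of s̃_{p′} over the algebraic closure. By Lemma 4.1(b), v has at least p² distinct eigenvalues on V. Their multiplicities are invariant under multiplication by p-th roots of unity.

The group C acts on V through a factor GL_m^{ε′}(q′) with p | q′−ε′. Write m = Σ_j p^{i_j}, with each power occurring fewer than p times. By [We, CF], R acts on V = ⊕V_j as a direct product ∏P_{i_j}. Here P_i is absolutely irreducible of degree p^i, and P_i = P_{i−1} ≀ C_p for i ≥ 2.

Suppose there are at least two summands. For g in one direct factor, the scalar [v,g] is trivial on another summand, so [v,g] = 1. Hence v is scalar on every V_j. By uniqueness of base-p expansions, p equal nonzero multiplicities would require some power to occur p times. This is a contradiction.

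So R acts as P_{i−1} ≀ C_p with i ≥ 2. Suppose v permutes the p blocks of the wreath product nontrivially. Then its commutator with a nonscalar element of the first copy of P_{i−1} is nonscalar, which is impossible. So v lies in the base group. As before, it is then scalar on each block and has at most p eigenvalues. This contradiction proves the claim.

Thus s_p^p = 1, and (I) applies. By (Q4), some irreducible character of an r-subgroup of K occurs in exactly one member of X. That character is Γ_1-fixed, so this member of X is too.

**Case 2: other types, p odd.** By Lemma 4.1(a) and (Q3), observation (I) applies. We may therefore assume that p divides |A(s)|. Then p = 3, the type is E_6, and J is stable under the rotation of order 3. So C°(s) has type D_4, 4A_1 or 3A_2.

Let c be the pinned automorphism of the algebraic group underlying K̃ that induces −w_0 on the root datum, where w_0 is the longest element of the Weyl group. It commutes with F and inverts K̃/K. Since −w_0 and −1 differ by an F-fixed element of the Weyl group, c sends each Deligne–Lusztig character to its complex conjugate. By (Q2), the same holds for θ̃.

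Let κ be the composite of c and complex conjugation. Then κ permutes X and inverts the action of K̃/K. An element σ ∈ Γ_1 commutes with the transitive abelian group K̃/K, so it acts on X as an element of that group. It also commutes with κ, so σ² acts trivially. As p is odd, σ acts trivially.

**Case 3: other types, p = 2, and s is not a 2-element.** Here o(s) ∈ {3,5,6}. By Lemma 4.1, C°(s) has no factor of type F_4, E_7 or E_8, since such a factor would force s² = 1. So ψ is 2-rational and (I) applies.

We may assume that |A(s)| is even. Then o(s) = 6, the type is E_7, and J consists of the two nodes of mark 3. The roots of C°(s) are those whose coefficients at these nodes have sum divisible by 6. They form a system 3A_2. The roots of C(s_{2′}) are those for which this sum is divisible by 3. They form a system A_5+A_2.

Therefore |C(s_{2′})^F : C°(s)^F| has the same 2-part as

$$|\mathrm{GL}_6^\epsilon(q):\mathrm{GL}_3^\epsilon(q)^2|\quad\text{or}\quad|\mathrm{GL}_6^\epsilon(q):\mathrm{GL}_3(q^2)|$$

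for some sign ε. The first index is divisible by (q²+1)(q³+ε), and the second by (q−ε)(q³−ε). So both are divisible by 4. As |A(s)| = 2, this contradicts (II) and (Q5).

**Case 4: other types, p = 2, and s is a 2-element.** Then θ ∈ ℰ_2(K,1).

Suppose θ lies in the principal block, so that θ(1) is odd. By (Q6) we may assume that the type is E_6. If s² = 1, then (I) finishes the proof. Otherwise J consists of two nodes of mark 2, and C(s) is connected of type A_3+2A_1.

In that case |K\*:C(s)^F|_{r′} is the value at q of an integer polynomial, which is a quotient of products of factors x^d ± 1. Modulo 2 the signs are irrelevant and q ≡ 1. So this index has the parity of |W(E_6):W(A_3+2A_1)| = 540. This contradicts (Q1).

Now suppose θ lies in a non-principal block. If the defect group is central, it has order at most 2, and θ is 2-rational. By (Q5), only the two blocks of E_8 remain.

If o(s) = 4, then C(s) has type D_5+A_3 or A_7+A_1, so ℚ(θ) ⊆ ℚ_4 by (Q2). If s² = 1, then ℚ(θ) = ℚ(ψ). So if θ is not 2-rational, (Q3) shows that ℚ(θ) is a quadratic field different from ℚ_3. Some Galois automorphism then fixes θ and inverts ζ_3. But such an automorphism interchanges the two blocks, a contradiction. ∎

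### 4.3. The remaining groups

**Proposition 4.3.** *Let S be quasisimple, and let θ ∈ Irr(S) have height zero and defect group D. Suppose that θ is not Γ-fixed, and that θ_D has a linear constituent λ with λ^{p^e} = 1. Then one of the following holds.*

(i) *The universal covering group of S is a group K as in §4.1, and the inflation of θ to K is not rigid.*

(ii) *p = 2 and S is the Tits group.*

*Proof.* If the universal cover is such a group K, apply Lemma 3.1(a) and Proposition 4.2. Otherwise, by the classification, either S/Z(S) is listed in (Q7), or p = 2 and it is of Lie type in characteristic 2.

We first remove Z_p = O_p(Z(S)). Let ℱ be the fusion system of the block on D. By [BLO, Proposition 5.5] there is a (D,D)-biset with orbits D×_{(R_j,φ_j)}D, where the φ_j are morphisms in ℱ, such that

- N = Σ_j |D:R_j| is prime to p, and
- λ′ = ∏_j tr_{R_j}^D(λ∘φ_j) is ℱ-stable, where tr denotes transfer.

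The order of λ′ divides p^e. An element z ∈ Z_p transfers to z^{|D:R_j|} in R_j, and φ_j fixes this element. So λ′(z) = λ(z)^N. Replacing λ′ by a power, we may assume that it agrees with λ^{-1} on Z_p.

The Broué–Puig construction [BP] gives an irreducible character θ_0 = λ′∗θ of the same degree in the same block. For a p-element u and a p-regular y ∈ C_S(u), it is given by

$$\theta_0(uy)=\sum_f\lambda'(u,f)\,\theta(fuy).$$

Here f runs over the block idempotents of C_S(u) associated with the block, and λ′(u,f) is the value of λ′ at a suitable conjugate of u. The idempotents f and the values of λ′ are Γ-fixed. So this invertible operation commutes with Γ, and θ_0 is not Γ-fixed. Also θ_0 is trivial on Z_p. By Lemma 3.1(b), it has height zero as a character of S/Z_p.

For the groups in (Q7), this forces (ii). For the other groups of Lie type in characteristic p = 2, a height-zero character has odd degree or defect zero [Hum]. It is then 2-rational by (Q6), a contradiction. ∎

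**Lemma 4.4.** *In case (ii) we have e = 1, and θ has odd degree and extends to Ŝ = Aut(S). Let P̂ ∈ Syl_2(Ŝ) and P = P̂∩S. Let V afford an extension of θ, and let V_0 be the fixed space of the Frattini subgroup Φ(P). Then N_Ŝ(P) = P̂, the dimension of V_0 is even, and the character of P̂ on V_0 is rational.*

*Proof.* We use the following facts, obtained from the character table and the maximal subgroups in [At].

- We have |Ŝ:S| = 2 and N_S(P) = P. The non-principal 2-blocks of S have defect zero.
- The odd degrees of S are 1, 27, 27, 325, 351, 351, 351, 675. All eight characters extend to Ŝ with unchanged fields.
- A complex conjugate pair of degree 27 and a pair of degree 351 have field ℚ_4. The other four are rational. No other irreducible character has ℚ_4 in its field.
- If φ has degree 27, then φ² is the sum of its complex conjugate, the rational character of degree 351, and one non-real character of degree 351.

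So θ belongs to one of the two pairs, e = 1, and N_Ŝ(P) = P̂. By [RSF], there is a level-preserving bijection between the odd-degree characters of a group and those of its Sylow 2-normalizer. So in each of Lin(P) and Lin(P̂), half the elements have order 4 and the rest have order at most 2. Each of these groups therefore has exactly one nontrivial square. Call these ν and ν̂.

For a character ξ of S, let b(ξ) ∈ 𝔽_2 be the coefficient of ν in π(ξ_P). It is the parity of the number of linear constituents of order 4, and it is invariant under complex conjugation. If ℚ_4 ⊄ ℚ(ξ), a Galois automorphism pairs off these constituents, so b(ξ) = 0.

For λ ∈ Lin(P) of order 4, Mackey's formula and Lemma 2.1(a) give b(λ^S) = 1. So b = 1 on at least one of the two pairs. Since π(φ_P²) = π(φ_P)² and ν² = 1, we have b(φ²) = 0. So b takes the same value on both pairs. Hence b(θ) = 1, and dim V_0 is even.

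The sum of the P-eigenspaces in V for the linear characters of order 4 is P̂-stable and has odd dimension. It therefore contains a linear character of P̂, whose square is nontrivial on P. Thus ν̂_P ≠ 1.

It follows that the linear constituents of P̂ on V_0 have order at most 2. The nonlinear constituents are induced from rational linear characters of P. So the character of V_0 is rational. ∎

## 5. Lusztig induction above a normal subgroup

**Proposition 5.1.** *Let E ⊴ G be a central product of quasisimple groups S_1,…,S_n, each with universal cover K as in §4.1. Let θ = θ_1⊗⋯⊗θ_n ∈ Irr(E) be G-invariant, with θ_1 not rigid. Let χ ∈ Irr(G) lie over θ. Then there are a subgroup H with Z(G) ≤ H < G, a character η ∈ Irr(H), and a ℤ-linear combination M of diagonal bimodules such that χ = M(η) and d(χ) = d(η).*

We make field automorphisms algebraic by restriction of scalars, an idea used by Digne [Di] and Ruhstorfer [Ru]. The passage from E to G follows Marcus [Mar].

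*Proof.* **Step 1: an algebraic action of G.** By [GLS, Theorem 2.5.1], we can write K as the fixed points of γF_0^m on **K**_0. Here F_0 is the standard r-power Frobenius map or an exceptional isogeny, and γ is a possibly trivial graph automorphism commuting with F_0. The group Aut(K) is the split extension of the inner-diagonal automorphisms by ⟨F_0⟩ and, if γ = 1, the algebraic graph automorphisms. The automorphism F_0 of K has order m·o(γ).

On **K**_0^m put ρ(g_1,…,g_m) = (γg_m,g_1,…,g_{m−1}), and let F_0 act on each coordinate. The first projection identifies the fixed points of ρF_0 with K. On these fixed points F_0 acts as ρ^{-1}, which is algebraic and has order m·o(γ). Inner-diagonal automorphisms come from the fixed points of the adjoint group, and graph automorphisms act on each coordinate. So Aut(K) acts on **K**_0^m by algebraic automorphisms commuting with ρF_0.

Put **G** = (**K**_0^m)^n, and from now on let F act as ρF_0 on each of the n factors. Then E = **G**^F/Z_0 for a central subgroup Z_0. Through G → Aut(K) ≀ Sym(n), the group G acts on **G** by algebraic automorphisms commuting with F. This action lifts the action on E. Elements of E act by conjugation by their preimages.

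**Step 2: a stable Levi subgroup.** Choose (**T**,ϑ) such that θ occurs in the Deligne–Lusztig character R_**T**^**G**(ϑ). As in [DL, §5], view ϑ as an F-invariant character x of the cocharacter lattice Y(**T**).

Deligne–Lusztig induction is compatible with products and with restriction of scalars. For the latter, a Borel subgroup B×F_0(B)×⋯×F_0^{m−1}(B) gives the same variety as B. So we may assume that the restriction x_1 of x to the first simple factor corresponds to the label s_0 of θ_1.

Let Σ be the group of algebraic automorphisms of **G** that stabilize **T** and x. Let **A** be the identity component of **T**^Σ. As an abstract automorphism of **G**, the map F normalizes the group of algebraic automorphisms, and it stabilizes **T** and x. Hence it normalizes Σ, and **A** is F-stable.

Since θ_1 is not rigid, some nonzero cocharacter v of the first simple factor is fixed by the stabilizer of x_1 in Ŵ. The Σ-orbit of v has at most one member in each simple factor. Its sum is therefore nonzero, and **A** ≠ 1.

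Thus **L** = C_**G**(**A**) is a proper F-stable Levi subgroup. Its Weyl group contains the stabilizer of x in the Weyl group of **G**. Equivalently, **L**\* contains the full centralizer of the semisimple label of θ.

Let H be the subgroup of G that acts trivially on **A**. Then Z(G) ≤ H and H∩E = **L**^F/Z_0, so H < G. A generic cocharacter of **A** defines an H-stable parabolic subgroup **LU**, with unipotent radical **U**.

We claim that G = EH. Let a ∈ G. Since a fixes θ, the pairs (**T**,ϑ) and a(**T**,ϑ) are geometrically conjugate [DL, Corollary 6.3]. So ad(g)∘a ∈ Σ for some g ∈ **G**. This automorphism centralizes **A**, and so does its F-conjugate ad(F(g))∘a. Hence F(g)g^{-1} ∈ **L**. By Lang's theorem, lg ∈ **G**^F for some l ∈ **L**. Since ad(lg)∘a centralizes **A**, the claim follows.

If a ∈ H, then the element g above lies in **L**. So H stabilizes the geometric conjugacy class of (**T**,ϑ) in **L**.

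**Step 3: the character η.** By [DM91, Theorem 13.25], there is a unique ξ in the corresponding geometric series of **L**^F with θ = ±R_**L**^**G**(ξ). By uniqueness, ξ is H-invariant. It is trivial on Z_0, and θ(1) = |**G**^F:**L**^F|_{r′}ξ(1).

Put

$$Y=\{a\mathbf U: a^{-1}F(a)\in\mathbf U\,F(\mathbf U)\}/Z_0,\qquad \Delta=\{(gh,h):g\in E,\ h\in H\}\le G\times H .$$

The group Δ acts on Y by (gh,h)·a**U** = g·h(a)**U**.

Choose a prime ℓ ∤ |**G**^F|. By [BR, Theorem 11.8], the part of the ℓ-adic cohomology H_c^\*(Y) on which H∩E acts through the dual ξ^∨ is concentrated in one degree. Call it B. As a module for E×(H∩E), it affords θ⊠ξ^∨. It is Δ-stable because ξ is H-invariant.

Let V afford χ. The group H acts on W = Hom_E(B,V) through the elements (h,h). As an (H∩E)-module, W is a sum of χ(1)/θ(1) copies of ξ. Evaluation is an isomorphism of G-modules

$$B\otimes_{H\cap E}W\ \cong\ V,$$

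where g ∈ G acts on the left side as (g,h)⊗h, for any h with (g,h) ∈ Δ. A proper nonzero H-submodule of W would give a proper nonzero G-submodule of V. So W affords some η ∈ Irr(H).

We have χ(1)/η(1) = θ(1)/ξ(1) = |G:H|_{r′}, and therefore d(χ) = d(η). Let ℒ be the Lefschetz character of Δ on Y. The isomorphism above says that ±Ind_Δ^{G×H}(ℒ), viewed as a virtual bimodule, sends η to χ.

**Step 4: the bimodule is diagonal.** The character ℒ is integer-valued and independent of ℓ ≠ r [DL, Proposition 3.3]. We may therefore compute it with p-adic cohomology. By Rickard [Ri, §3], RΓ_c(Y,ℤ_p) is represented by a bounded complex whose terms are summands of finite sums of modules ℤ_p[Δ/Δ_y], with y ∈ Y.

Each stabilizer Δ_y meets G×1 in an r-group and meets 1×H trivially. Inducing the terms of the complex to G×H thus gives diagonal bimodules. Their alternating sum, with the appropriate sign, is the required M. ∎

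## 6. Proof of Theorem A

Suppose that a bad character χ ∈ Irr(G) exists. Choose one with |G:Z(G)| minimal, and then with |G| minimal. Put Z = Z(G). Fix a defect group D and a p-regular y ∈ C_G(D) with ι(χ_y) ≠ 0.

**First reductions.** By Lemma 3.1(b) with α = 1, the character χ is faithful. Suppose χ = η^G for a character η of some H < G. Then Z ≤ H and d(η) = d(χ), so η is bad by Lemma 2.4. This contradicts minimality, so χ is primitive.

Since ι(χ_y) ≠ 0, the restriction χ_D has a linear constituent λ with λ^{p^e} = 1. As O_p(Z) ≤ D, the character of Z under χ is Γ-fixed. In particular G ≠ Z.

Let N/Z be a minimal normal subgroup of G/Z, and let θ be the irreducible constituent of χ_N. Suppose θ is Γ-fixed. By Lemma 3.2 and Gallagher's theorem, χ = αβ on a central extension G̃, where α is a Γ-fixed extension of θ and β ∈ Irr(G̃/N). By Lemma 3.1, β is bad. But the centre of G̃/N has index at most |G:N| < |G:Z|. Hence **θ is not Γ-fixed**.

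Suppose N/Z is abelian. Since χ is faithful and primitive, Z(N) = Z. The faithful character θ then vanishes off Z, so it is Γ-fixed. This is a contradiction.

Thus N = ZE, where E = [N,N] is a central product of quasisimple groups S_1,…,S_n permuted transitively by G. Write θ_E = θ_1⊗⋯⊗θ_n. The θ_j are G-conjugate, so θ_1 is not Γ-fixed. By (MK), applied twice, θ_1 has height zero and defect group D∩S_1. The restriction of λ to this defect group lies under θ_1. So Proposition 4.3 applies.

**Case (i).** Proposition 5.1 and Lemma 2.4 give a bad character of a subgroup H with Z ≤ H < G. This contradicts minimality.

**Case (ii).** Here p = 2 and e = 1. Use the notation of Lemma 4.4. Identify E with S^n in such a way that all θ_j are equal and D∩E = P^n. Conjugation gives a homomorphism G → Ŝ ≀ Sym(n). Through it, V^{⊗n} affords an extension α of θ_E to G. Write χ = αβ with β ∈ Irr(G/E).

The group D maps into P̂ ≀ Sym(n). The element y centralizes P^n, so it maps into P̂^n. Having odd order, it maps to 1. Hence χ_y = α_D·β_y.

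Every linear character of D of order at most 2 is trivial on Φ(P^n), and β is trivial on E. So only the Φ(P^n)-fixed space V_0^{⊗n} contributes to ι(χ_y). Let α_0 be the character of D on this space.

The values of α_0 are products of character values of P̂ on V_0. By Lemma 4.4, α_0 is therefore rational and has even degree. By Lemma 2.1,

$$\iota(\chi_y)=\iota(\alpha_0\beta_y)=\overline{\alpha_0(1)}\;\iota(\beta_y)=0 .$$

This final contradiction proves Theorem A. ∎

## 7. Proofs of the consequences

**Proof of Theorem B.** Subtract the congruences of Theorem A for e = a and e = a−1. This gives

$$\sum_{\lambda\in\operatorname{Lin}(D),\ o(\lambda)=p^a}[\chi_y,\lambda]\ \equiv\ \chi(y)\ \not\equiv\ 0\pmod{\mathfrak p}.\tag{3}$$

So D has a linear character of order p^a, and p^a divides the exponent of D/[D,D].

The values χ(yu) lie in ℚ_{m|D|} and have level at most a. So they lie in ℚ_{p^a m}. Suppose that σ ∈ Gal(ℚ_{p^a m}/ℚ_{pm}) fixes all of them. By (1), the coefficients in (3) lie in ℚ_m, and hence [χ_y,λ^σ] = [χ_y,λ].

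Since σ has p-power order, (3) forces σ to fix some λ of order p^a. Thus σ = 1, which proves the equality of fields. As a ≥ 2, the restriction of χ to ⟨y⟩×D ≤ N_G(D) has level a. ∎

**Proof of Theorem C.** A character of p′-degree has height zero and defect group P. If a ≥ 2, apply Theorem B with y = 1. If a = 1, the values of χ_P lie in ℚ_{|P|} and have level at most 1, so they lie in ℚ_p. ∎

**Proof of Corollary D.** Both kinds of induction are given by ℤ-linear combinations of diagonal bimodules. For Lusztig induction, this is the argument of Step 4 in §5. So lev(χ) ≤ lev(η) by Lemma 2.4.

Since p ∤ χ(1), the degree formula shows that p divides neither η(1) nor |G:H|. Hence η has height zero, and p^{d(η)} = |P| for P ∈ Syl_p(G).

Put e = lev(η)−1 and suppose lev(χ) ≤ e. By Lemma 2.1(c), ι detects χ on P. By Lemma 2.4, ι detects η. Then η is bad, which is impossible by §6. ∎
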